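\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title{Open manifolds of dimension four with PIC1 curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the universal cover of a complete noncompact PIC1 four-manifold is homeomorphic to $\mathbb{R}^4$. No curvature bound, noncollapsing or volume growth condition is assumed. This is a four-dimensional counterpart of the theorem of Schoen and Yau on open three-manifolds of positive Ricci curvature. It confirms, up to homeomorphism, the simply connected four-dimensional case of a conjecture of Topping. The topology at infinity is controlled by a radius estimate for stable minimal disks of codimension two.
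\end{abstract}

\section{Introduction}

Write $K_{ij}=R_{ijij}$. Following Micallef and Moore \cite{MM}, a Riemannian manifold of dimension at least $4$ is called PIC1 if
\begin{equation}\label{pic1}
K_{13}+\ell^2K_{14}+K_{23}+\ell^2K_{24}-2\ell R_{1234}>0
\end{equation}
for every orthonormal four-frame and every $\ell\in[0,1]$. The case $\ell=1$ is positive isotropic curvature (PIC). The case $\ell=0$ reads $K_{13}+K_{23}>0$ and implies $\Ric>0$. In dimension three, PIC1 is understood to mean $\Ric>0$.

The topology of compact manifolds under these conditions is now known. Compact PIC1 manifolds are spherical space forms by Brendle \cite{B08}. Compact PIC manifolds were classified in dimension four by Hamilton \cite{H97} and Chen-Tang-Zhu \cite{CTZ}, and for $n\geq12$ by Brendle \cite{B19} and Huang \cite{Hu19,Hu23}. After further progress by Chen \cite{Ch} and Cho \cite{Cho}, the classification was completed by Brendle-Tsiamis \cite{BT}. Huang \cite{Hu23b} treated open manifolds with uniformly positive isotropic curvature and bounded geometry.

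Much less is known for open manifolds without bounded geometry. Topping \cite{To} conjectured that every complete noncompact PIC1 manifold is diffeomorphic to Euclidean space. For $n=3$ this is the theorem of Schoen-Yau \cite{SY82}. In higher dimensions it was proved by He-Lee \cite{HL} under the assumption of Euclidean volume growth, and Shen \cite{Sh} obtained strong topological restrictions when a Busemann function is proper. The related pinching conjecture was recently proved in \cite{DLSST}. Our main result needs no additional hypothesis.

\begin{thm}\label{main}
Let $(M,g)$ be a connected, complete, noncompact PIC1 manifold of dimension $4$. Then the universal cover of $M$ is homeomorphic to $\mathbb{R}^4$.
\end{thm}

\noindent The products $\mathbb{S}^2\times\mathbb{R}^2$ and $\mathbb{S}^3\times\mathbb{R}$ show that the inequality in (\ref{pic1}) must be strict. Theorem \ref{main} falls short of the full four-dimensional conjecture in two respects: we do not determine the smooth structure, and we do not exclude an infinite fundamental group.

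The main point is that the universal cover is simply connected at infinity. For contractible four-manifolds this property was obtained by Chodosh-M\'aximo-Mukherjee \cite{CMM} for tame manifolds of uniformly positive scalar curvature, and by An-Yoon \cite{AY} for nonnegative Ricci curvature and Euclidean volume growth. In our setting the curvature may decay and the manifold may collapse at infinity.

\begin{cor}\label{cor}
A complete noncompact PIC1 four-manifold has torsion free fundamental group, and it is homeomorphic to $\mathbb{R}^4$ if it is simply connected. If the interior of a compact contractible four-manifold $X$ has a complete PIC1 metric, then $\partial X$ is simply connected.
\end{cor}

Gromov and Schoen conjectured that a positive lower bound on the isotropic curvature bounds the radius of stable minimal disks. Chow-Wang \cite{CW} disproved this in every dimension. Our method shows that in dimension four the conjectured bound holds for immersed disks once the Ricci tensor is two-nonnegative.

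\begin{thm}\label{radius}
Let $(M,g)$ be a Riemannian four-manifold, not necessarily complete, such that
\[
K_{13}+K_{14}+K_{23}+K_{24}-2R_{1234}\geq\sigma>0,\qquad \Ric_{11}+\Ric_{22}\geq0
\]
for all orthonormal frames. Then every point of a compact, immersed, stable minimal disk in $M$ has intrinsic distance at most $2\pi/\sqrt\sigma$ from the boundary.
\end{thm}

As in \cite{SY82}, we study least area disks spanning far away loops. Three difficulties have to be overcome.

The first is that in codimension two the stability inequality is not scalar. Micallef \cite{Mi} used the complex structure of the normal bundle to treat parabolic surfaces in $\mathbb{R}^4$; for later work in this direction see \cite{Li,FS,ST,LW}. We have no control of the conformal type. Instead we show that stability yields two positive functions solving the nonlinear system (\ref{system}). From them we build a larger conformal metric on the disk which satisfies a scalar inequality of the kind studied by Fischer-Colbrie-Schoen \cite{FCS} and Pogorelov \cite{Po}.

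The second is that minimizing sequences may escape to infinity. If the volume growth is faster than quadratic, a Heintze-Karcher inequality \cite{HK} prevents this. Otherwise we make a conformal change by a function which is harmonic near infinity; in dimension four this preserves PIC.

The third is that least area disks may have branch points. We remove them using Moore's bumpy metric theorem \cite{Mo}; compare White \cite{W}.

Section 2 contains the estimates for stable disks, and Section 3 the existence theory. The theorems are proved in Section 4. Branch points are dealt with in the appendix.

\section{Stable minimal disks}

Let $D_r=\{|z|\leq r\}\subset\mathbb{C}$ and $D=D_1$. On $D$, gradients, Laplacians and integrals are Euclidean unless otherwise indicated.

\vspace{0.2cm}
\noindent{\bf Definition.} Let $\lambda,q$ be smooth real functions on $D$ and let $\alpha$ be a smooth real $1$-form. Write $d\alpha=B\,dx\wedge dy$ and $\rho_\pm=q\pm B$. We call $(\lambda,\alpha,q)$ a \emph{stable triple} if
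\begin{equation}\label{signs}
\rho_+\geq0,\qquad\rho_-\geq0,\qquad\Delta\lambda\leq q,
\end{equation}
and there is $\mu>0$ such that
\begin{equation}\label{stab}
Q(s):=\int_D|ds+i\alpha s|^2-q|s|^2\geq\mu\int_D|s|^2\quad\text{for all }s\in H^1_0(D,\mathbb{C}).
\end{equation}
We then put $h=e^{2\lambda}|dz|^2$ and $\varrho=e^{-2\lambda}\min\{\rho_+,\rho_-\}$.
\vspace{0.2cm}

For a positive function $\phi$ on a Riemannian four-manifold $(M,g)$ define
\begin{align*}
\sigma_\phi&=\min(K_{13}+K_{14}+K_{23}+K_{24}-2R_{1234})-2\phi^{-1}\Delta_g\phi,\\
\tau_\phi&=\min(\Ric_{11}+\Ric_{22})-2\phi^{-1}\Delta_g\phi,
\end{align*}
where the minima are over $g$-orthonormal frames at the given point.

\begin{lem}\label{triple} (cf. \cite{Mi})
Let $u$ be a conformal immersion of a neighborhood of $D$ into $M$ which is minimal and stable for $\phi^2g$. Suppose $\sigma_\phi\geq0$ and $\tau_\phi\geq0$ along $u$. Then there is a stable triple on $D$ with $h=u^*g$ and $\varrho\geq\frac12\sigma_\phi\circ u$.
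\end{lem}

\noindent{\bf Proof.} Take a $g$-orthonormal frame along $u$ with $e_1,e_2$ tangent and $e_3,e_4$ normal. Let $\alpha$ be the normal connection form, which is conformally invariant, and let $A^\circ$ be the trace free second fundamental form for $g$. Put $S=K_{13}+K_{14}+K_{23}+K_{24}$. The corresponding sum for $\phi^2g$ equals $\phi^{-2}(S-2\phi^{-1}\Delta_g\phi)$.

Identify normal fields with complex functions by means of the frame $\phi^{-1}e_3$, $\phi^{-1}e_4$. Averaging the second variation of area for $s$ and $is$ gives $Q(s)\geq0$, where
\[
q=\tfrac12e^{2\lambda}\big(S-2\phi^{-1}\Delta_g\phi+|A^\circ|^2\big).
\]
This holds on a disk larger than $D$. By unique continuation the first Dirichlet eigenvalue of $Q$ on $D$ is therefore positive, which is (\ref{stab}).

The Ricci equation gives $e^{-2\lambda}|B|\leq|R_{1234}|+\frac12|A^\circ|^2$. Hence $e^{-2\lambda}\rho_\pm\geq\frac12\sigma_\phi$. The Gauss equation gives $-e^{-2\lambda}\Delta\lambda\geq K_{12}-\frac12|A^\circ|^2$. Since $2K_{12}+S=\Ric_{11}+\Ric_{22}$, we get $e^{-2\lambda}(q-\Delta\lambda)\geq\frac12\tau_\phi\geq0$. \hfill$\Box$

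\vspace{0.2cm}
The next lemma replaces the positive Jacobi field which is available in codimension one.

\begin{lem}\label{exist}
For every stable triple there are smooth functions $P_+,P_-\geq1$ on $D$, equal to $1$ on $\partial D$, such that
\begin{equation}\label{system}
\Delta P_\pm=\frac{|\nabla P_\pm|^2}{G}-\rho_\pm G,\qquad G=P_++P_-.
\end{equation}
\end{lem}

\noindent{\bf Proof.} For $t\in(0,1]$ let $\alpha^t$ be the pullback of $\alpha$ by $z\mapsto tz$, and put $q^t(z)=t^2q(tz)$. Define $B^t,\rho^t_\pm,Q^t$ accordingly. Then $q^t\geq0$ and $Q^t(s)\geq\mu t^2\int|s|^2$ on $H^1_0(D,\mathbb{C})$.

\vspace{0.2cm}
\noindent{\bf Claim.} Solutions $P_\pm\geq1$ of (\ref{system}) with data $\rho^t_\pm$ and boundary value $1$ are bounded above independently of $t$.
\vspace{0.2cm}

Put $\chi=\frac12(P_+-P_-)$ and $f=\sqrt G$. The difference and the sum of the two equations give
\[
\operatorname{div}(G^{-1}\nabla\chi)=-B^t,\qquad\Delta f=\big(G^{-2}|\nabla\chi|^2-q^t\big)f.
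\]
So $\beta=-G^{-1}*d\chi$ satisfies $d\beta=d\alpha^t$. As $D$ is simply connected, $\beta=\alpha^t+d\vartheta$ for a real function $\vartheta$. The function $v=f-\sqrt2$ is nonnegative and vanishes on $\partial D$. Multiplying the equation $\Delta f=(|\beta|^2-q^t)f$ by $v$ and integrating, we find
\begin{align*}
\mu t^2\int v^2\leq Q^t(e^{i\vartheta}v)&=\int|\nabla v|^2+(|\beta|^2-q^t)v^2\\
&=-\sqrt2\int(|\beta|^2-q^t)v\leq\sqrt2\,t^2\max q\int v.
\end{align*}
Thus $f$ is uniformly bounded in $L^2$. Now $-\Delta v\leq q^tf$, and the Green function of $D$ is bounded in $L^2$ uniformly in its pole. The claim follows.

For $t\in[-1,0]$ put $\rho_\pm^t=0$, and for all $t\in[-1,1]$ put $c(t)=\min\{1+t,1\}$. For $P=(P_+,P_-)\in C^1(D)^2$ let $\bar G=\max\{P_++P_-,2\}$, and let $T_t(P)=\hat P$ be the solution of
\[
\Delta\hat P_\pm=c(t)\bar G^{-1}|\nabla P_\pm|^2-\rho^t_\pm\bar G,\qquad\hat P_\pm|_{\partial D}=1.
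\]
By the $W^{2,p}$ estimates, $T$ is continuous and compact on $[-1,1]\times C^1(D)^2$, and $T_{-1}$ is constant.

A fixed point is of class $C^2$. Because $\rho^t_\pm\geq0$, the minimum principle gives $P_\pm\geq1$. Hence $\bar G=G$ and $P$ is smooth. For $t\leq0$ the maximum principle gives $P_\pm=1$, and for $t>0$ the claim bounds $P_\pm$. So each $P_\pm$ is uniformly bounded, is constant on $\partial D$, and satisfies the scalar inequality $|\Delta P_\pm|\leq C(1+|\nabla P_\pm|^2)$. These three properties imply a uniform $C^1$ bound \cite{AC}. By the Leray-Schauder theorem \cite[Theorem 11.6]{GT}, $T_1$ has a fixed point. \hfill$\Box$

\begin{prop}\label{scalar}
For every stable triple there are a conformal metric $h'\geq4h$ and a smooth function $\theta$ on $D$ such that
\begin{align}
K'-\Delta'\theta&\geq\tfrac12|\nabla'\theta|^2+\tfrac14\varrho,\label{first}\\
-\Delta'\theta&\geq\tfrac12|\nabla'\theta|^2+\tfrac12\varrho.\label{second}
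\end{align}
Here the Gauss curvature $K'$ and the primed operators are those of $h'$.
\end{prop}

\noindent{\bf Proof.} Let $P_\pm$ be as in Lemma \ref{exist}. Put $\xi=\log P_+$, $\eta=\log P_-$ and $p=P_+/G\in(0,1)$. Then (\ref{system}) becomes
\begin{equation}\label{logs}
-\Delta\xi=\frac{\rho_+}{p}+(1-p)|\nabla\xi|^2,\qquad-\Delta\eta=\frac{\rho_-}{1-p}+p|\nabla\eta|^2.
\end{equation}
Define
\[
\theta=\log\frac{P_+P_-}{G},\qquad h'=\frac{h}{p(1-p)}=e^{2\lambda'}|dz|^2.
\]
Then $h'\geq4h$, $\lambda'+\theta=\lambda+\frac12(\xi+\eta)$ and $\nabla\theta=(1-p)\nabla\xi+p\nabla\eta$. Also
\[
\mathcal V:=\frac{1-p}{p}\rho_++\frac{p}{1-p}\rho_-\geq\varrho e^{2\lambda}\,\frac{p^2+(1-p)^2}{p(1-p)}\geq\tfrac12\varrho e^{2\lambda'}.
\]
Using (\ref{logs}), the inequality $\Delta\lambda\leq\frac12(\rho_++\rho_-)$ and convexity, we get
\[
-\Delta\lambda'-\Delta\theta\geq\tfrac12\mathcal V+\tfrac12\big((1-p)|\nabla\xi|^2+p|\nabla\eta|^2\big)\geq\tfrac12\mathcal V+\tfrac12|\nabla\theta|^2.
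\]
This gives (\ref{first}). Next,
\begin{align*}
-\Delta\theta&=-(1-p)\Delta\xi-p\Delta\eta+p(1-p)|\nabla\xi-\nabla\eta|^2\\
&\geq\mathcal V+(1-p)^2|\nabla\xi|^2+p^2|\nabla\eta|^2\geq\mathcal V+\tfrac12|\nabla\theta|^2,
\end{align*}
which gives (\ref{second}). \hfill$\Box$

\vspace{0.2cm}
For Theorem \ref{main} we need an estimate that uses a positive lower bound for $\varrho$ only near the center of the disk.

\begin{prop}\label{local}
Suppose that a stable triple satisfies $\varrho\geq\delta>0$ on a closed set $\mathcal G\subset D$.

(i) For $0<r<1$ we have $\area_h(\mathcal G\cap D_r)\leq 8\pi/(\delta\log\frac1r)$.

(ii) If $D_{r_1}\subset\mathcal G$ for some $r_1\leq\frac14$, then some point of $D_{r_1}$ has $h$-distance at most $C_0$ from $\partial D$, where $C_0$ depends only on $\delta$ and $r_1$.
\end{prop}

\noindent{\bf Proof.} Let $\psi$ be Lipschitz and vanish on $\partial D$. Multiply (\ref{first}) and (\ref{second}) by $\psi^2$, integrate by parts, and use $2\psi\nabla\psi\cdot\nabla\theta-\frac12\psi^2|\nabla\theta|^2\leq2|\nabla\psi|^2$. This gives
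\begin{equation}\label{int}
2\int|\nabla\psi|^2+\int K'\psi^2\,dA'\geq0,\qquad\int\varrho\psi^2\,dA'\leq4\int|\nabla\psi|^2.
\end{equation}
The second inequality with $\psi=\min\{1,\log|z|/\log r\}$ proves (i), even with $h'$ in place of $h$.

For (ii) we first bound the area of $h'$-balls $B'(z,t)$, following Pogorelov \cite{Po}. Let $T<d_{h'}(z,\partial D)$, and let $l(t)$ be the length of $\partial B'(z,t)$. The Fiala-Hartman inequality says that $l'(t)\leq2\pi-\int_{B'(z,t)}K'dA'$ on $(0,T)$ in the sense of distributions; see \cite{Ca}. Take $\psi=(1-t/T)_+^2$, where $t=d_{h'}(z,\cdot)$. Integrating by parts twice in $t$ gives
\[
\int K'\psi^2\,dA'\leq2\pi-\int_0^T(\psi^2)''\,l\,dt=2\pi-\frac{12}{T^2}\int_0^T\Big(1-\frac tT\Big)^2l\,dt.
\]
Since $\int|\nabla\psi|^2=4T^{-2}\int_0^T(1-t/T)^2l\,dt$, the first inequality in (\ref{int}) yields $\int_0^T(1-t/T)^2l\,dt\leq\frac\pi2T^2$. Consequently
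\begin{equation}\label{quad}
\area_{h'}B'(z,t)\leq8\pi t^2\qquad\text{whenever }2t<d_{h'}(z,\partial D).
\end{equation}

By the proof of (i), $\area_{h'}(D_{r_1})\leq8\pi/\delta$. By the Cauchy-Schwarz inequality there is $r\in(r_1/2,r_1)$ such that $\partial D_r$ has $h'$-length at most $L:=4\pi/\sqrt{\delta\log2}$. Fix $z\in\partial D_r$, and suppose that $d_{h'}(z,\partial D)>2^{k+1}L$ for an integer $k\geq1$.

Let $\psi$ be the function of $t=d_{h'}(z,\cdot)$ which equals $1$ for $t\leq L$, vanishes for $t\geq2^kL$, and drops linearly by $1/k$ on each interval $[2^jL,2^{j+1}L]$ in between. By (\ref{quad}), $\int|\nabla\psi|^2\leq32\pi/k$. But $\psi=1$ on $\partial D_r$ and $\psi=0$ on $\partial D$, so $\int|\nabla\psi|^2\geq2\pi/\log(2/r_1)$. Hence $k\leq16\log(2/r_1)$. Since $h\leq h'$, this proves (ii). \hfill$\Box$

\section{Confinement of minimal surfaces}

In this section $(M,g)$ is a complete, noncompact, simply connected PIC1 four-manifold. It has one end, by the splitting theorem \cite{CG}. Fix $o\in M$ and put $V(R)=\vol B(o,R)$. Balls and distances refer to $g$.

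\begin{lem}\label{hk} (cf. \cite{HK})
Let $\Sigma$ be a branched immersed surface passing through $x$ which is proper and without boundary in $B(x,d)$. Suppose its mean curvature vector satisfies $|H|\leq\Lambda/d$ there. Then
\[
\area(\Sigma\cap B(x,d))\geq c(\Lambda)\,d^{-2}\vol B(x,d),\qquad c(\Lambda)>0.
\]
\end{lem}

\noindent{\bf Proof.} Every point of $B(x,d/2)$ is reached by a shortest geodesic from $\Sigma$ which has length less than $d/2$, starts in $B(x,d)$, and is normal to $\Sigma$. Those starting at branch points cover a null set.

Along any other such geodesic, with unit tangent $\nu$, take a parallel orthonormal frame $e_1,e_2,e_3$ of $\nu^\perp$ with $e_1,e_2$ initially tangent to $\Sigma$. Let $S$ be the shape operator of the tube, and put $a=\frac12(S_{11}+S_{22})$ and $b=S_{33}$. By the Riccati equation and (\ref{pic1}) with $\ell=0$,
\begin{align*}
a'&\leq-\tfrac12(K_{\nu1}+K_{\nu2})\leq0,\\
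(a+b)'&\leq-b^2-\tfrac12(K_{\nu1}+K_{\nu3})-\tfrac12(K_{\nu2}+K_{\nu3})\leq-b^2.
\end{align*}
So $a\leq a_0:=\Lambda/(2d)$. The function $w=a+b-a_0$ is nonincreasing and $w\leq b$. Hence $w'\leq-w^2$ as long as $w>0$, and therefore $w\leq1/t$.

It follows that $\operatorname{tr}S\leq2a_0+1/t$, so the Jacobian of the normal exponential map in polar coordinates is at most $te^{\Lambda/2}$. Thus $\vol B(x,d/2)\leq\frac\pi4e^{\Lambda/2}d^2\area(\Sigma\cap B(x,d))$. The Bishop-Gromov inequality finishes the proof. \hfill$\Box$

\vspace{0.2cm}
Let $E_R$ be the unbounded component of $M\setminus\overline{B(o,R)}$, let $Y_R=\partial E_R$, and let $U_R$ be the open $R/2$-neighborhood of $Y_R$. The set $M\setminus E_R$ is compact and connected. Since $M$ is simply connected, it is unicoherent, so $Y_R=\overline{E_R}\cap(M\setminus E_R)$ is connected.

\begin{lem}\label{weight}
There are a smooth function $\phi>0$, a constant $C$ and a sequence $R_i\to\infty$ such that $\sigma_\phi>0$ and $\tau_\phi>0$ on $M$, and
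\[
\sup_{U_{R_i}}|\nabla\log\phi|\leq\frac C{R_i},\qquad\frac{V(R_i)}{R_i^2}\inf_{U_{R_i}}\phi^2\to\infty.
\]
\end{lem}

\noindent{\bf Proof.} If $V(R)/R^2$ is unbounded as $R\to\infty$, take $\phi=1$. Otherwise $M$ is parabolic \cite{CY}. Let $\Omega_0$ be a small closed ball around $o$. By exhaustion and the Harnack inequality there is a positive harmonic function $w$ on $M\setminus\Omega_0$ which vanishes on $\partial\Omega_0$. Its flux $F$ through $\partial\Omega_0$ is positive.

Extended by zero, $w$ is a nonconstant subharmonic function, so it is unbounded. Let $m(R)=\max_{Y_R}w$. By the maximum principle $w\leq m(R)$ on $M\setminus E_R$, and hence $m(R)\to\infty$.

For large $R$ the Cheng-Yau estimate \cite{CY} gives $|\nabla\log w|\leq C/R$ outside $B(o,R/4)$. The connected set $Y_R$ is covered by a bounded number of balls of radius $R/8$ centered on it. Therefore $w\geq c\,m(R)$ on $U_R$. Let $\chi$ be a cutoff function equal to $1$ on $B(o,R/4)$ and to $0$ outside $B(o,R/2)$, with $|\nabla\chi|\leq4/R$. Then
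\[
F=-\int\nabla w\cdot\nabla\chi\leq C\,m(R)\,V(R)/R^2.
\]
Thus $m(R)^2V(R)/R^2\geq cF\,m(R)\to\infty$.

Choose a smooth $\hat w\geq0$ on $M$ which equals $w$ outside a compact set, and put $\phi=1+\varepsilon\hat w$. Then $\Delta_g\phi=\varepsilon\Delta_g\hat w$ has compact support. For small $\varepsilon>0$ we therefore have $\sigma_\phi,\tau_\phi>0$, and $\phi$ has the required properties. \hfill$\Box$

\vspace{0.2cm}
Fix $\phi$ as in Lemma \ref{weight} and put $\tilde g=\phi^2g$. The isotropic curvature of $\tilde g$ is at least $\phi^{-2}\sigma_\phi$, so $\tilde g$ is PIC.

\begin{prop}\label{barrier}
Let $K\subset M$ be compact and $A>0$. There are an open set $W$ with $K\subset W\subset M$, and a closed Riemannian manifold $(N,\hat g)$ containing $(W,\tilde g)$ isometrically as an open subset, with the following properties.

(a) The inclusion $W\to M$ extends to a continuous map $N\to M$.

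(b) Every branched minimal sphere in $N$ of area at most $A$ lies in $W$. The same holds for branched minimal disks with boundary in $K$.
\end{prop}

\noindent{\bf Proof.} Let $R=R_i$ be large, so that $K\subset B(o,R/2)$, and put $W=M\setminus\overline{E_R}$. Let $N$ be the double of a compact smooth domain whose interior contains $Z=(M\setminus E_R)\cup\overline{U_R}$. The folding map gives (a). Let $g_N$ be a metric on $N$ which equals $\tilde g$ near $Z$.

Choose a smooth $\zeta:N\to[0,1]$ which equals $1$ on $M\setminus E_R$, is supported in the union of $M\setminus E_R$ and the $R/8$-neighborhood of $Y_R$, and satisfies $|\nabla\zeta|_g\leq10/R$. Put
\[
\zeta_\varepsilon=\varepsilon+(1-\varepsilon)\zeta,\qquad\hat g=\zeta_\varepsilon^{-2}g_N.
\]
Let $\Sigma$ be a surface as in (b), and suppose that it contains a point $x\notin W$.

Assume first that $x$ is within distance $R/4$ of $Y_R$. Put $d=R\zeta_\varepsilon(x)/20$. The ball $B(x,d)$ lies in $U_R$, and so it misses $K$. On this ball $\frac12\zeta_\varepsilon(x)\leq\zeta_\varepsilon\leq\frac32\zeta_\varepsilon(x)$. Hence the mean curvature of $\Sigma$ for $g$ satisfies
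\[
|H|\leq2|\nabla\log(\phi/\zeta_\varepsilon)|\leq C/d.
\]
By Bishop-Gromov, $\vol B(x,d)\geq(d/3R)^4V(R)$. Lemma \ref{hk} now gives
\[
\area_{\hat g}\Sigma\geq c\,\frac{\inf_{U_R}\phi^2}{\zeta_\varepsilon(x)^2}\cdot\frac{d^2V(R)}{R^4}=c'\,\frac{V(R)}{R^2}\inf_{U_R}\phi^2,
\]
where $c'>0$ is independent of $i$ and $\varepsilon$. Fix $i$ so large that the right hand side exceeds $A$.

In the remaining case, $x$ is the center of a $g_N$-ball which misses the support of $\zeta$ and whose radius is independent of $x$ and $\varepsilon$. On this ball $\hat g=\varepsilon^{-2}g_N$. The monotonicity formula gives $\area_{\hat g}\Sigma\geq c''\varepsilon^{-2}$, which exceeds $A$ for small $\varepsilon$. Both cases are contradictory, so (b) holds. \hfill$\Box$

\section{Proof of Theorems 1.1 and 1.3}

We use two classical existence theorems in a closed Riemannian manifold $N$.

\vspace{0.1cm}
(E1) \cite{SU,MY} Given a smooth map $f:\mathbb{S}^2\to N$ which is not null-homotopic, there are finitely many, and at least one, branched minimal spheres with the following properties. Each minimizes energy and area in its homotopy class, their total area is at most that of $f$, and their homology classes add up to that of $f$.

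\vspace{0.1cm}
(E2) \cite{Mor} A null-homotopic smooth Jordan curve bounds a disk $u:D\to N$ of least area. The map $u$ is continuous, is conformal and harmonic in the interior, and maps $\partial D$ homeomorphically onto the curve.

\vspace{0.2cm}
\noindent{\bf Proof of Theorem \ref{main}.} We pass to the universal cover, so that Section 3 applies. Real analytic functions and metrics are dense in the strong $C^2$ topology \cite[Chapter 2]{Hi}. Completeness, the PIC1 condition and the conclusions of Lemma \ref{weight} persist under small perturbations in this topology. We may therefore assume that $g$, and then $\phi$, are real analytic.

\vspace{0.2cm}
\noindent{\bf Step 1.} \emph{$M$ is contractible.}

Suppose that a smooth map $f:\mathbb{S}^2\to M$ is not null-homotopic. Apply Proposition \ref{barrier} with $K=f(\mathbb{S}^2)$ and $A$ larger than the $\tilde g$-area of $f$. By (a), $f$ is not null-homotopic in $N$. By (E1) and (b), there is a nonconstant energy minimizing sphere in $(W,\tilde g)$.

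This contradicts the theorem of Micallef-Moore \cite{MM} that a nonconstant harmonic two-sphere in a PIC manifold of dimension $n\geq4$ has index at least $(n-3)/2$. So $\pi_2(M)=0$. As $M$ is open and has one end, $H_4(M)=0$ and $H_3(M)\cong H^1_c(M)=0$. By the theorems of Hurewicz and Whitehead, $M$ is contractible.

\vspace{0.2cm}
\noindent{\bf Step 2.} \emph{For every compact set $K\subset M$ there is $C_1$ such that each loop at distance more than $C_1$ from $K$ is null-homotopic in $M\setminus K$.}

We first fix the constants. Choose $\delta>0$ with $\sigma_\phi>2\delta$ on the closed $2$-neighborhood of $K$. By the monotonicity formula there is $c_0>0$ with the following property. If $d(x,K)\leq1$, then any branched $\tilde g$-minimal surface through $x$ with boundary outside $B(x,\frac14)$ has $g$-area at least $c_0$ in that ball. Choose $r_1\leq\frac14$ so small that
\[
a:=\frac{8\pi}{\delta\log(1/(2r_1))}<\min\Big\{c_0,\ \frac{\log2}{32\pi}\Big\}.
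\]
Let $C_1=C_0(\delta,r_1)+1$, where $C_0$ is the constant of Proposition \ref{local}.

Let $\gamma$ be a loop with $d(\gamma,K)>C_1$. We may assume that it is smooth and embedded. It bounds a smooth disk in $M$. Apply Proposition \ref{barrier} to the image of this disk, with $A$ larger than its $\tilde g$-area. By (E2) and (b), $\gamma$ bounds a disk $u:D\to W$ which has least $\tilde g$-area among disks in $W$. It is enough to show that $u$ misses $K$.

Suppose it does not. After a M\"obius transformation, $x_0:=u(0)\in K$. Choose $r<1$ so close to $1$ that $d(u(\partial D_r),K)>C_1$, and put
\[
v(z)=u(rz),\qquad\mathcal G=\{z\in D:\ d(v(z),x_0)\leq2\}.
\]
By Proposition \ref{approx} in the appendix, a lift of $v$ under a local diffeomorphism $\iota:U\to W$ is a smooth limit of conformal immersions $v_j$. These are stable and minimal on a neighborhood of $D$ for metrics $\tilde g_j\to\iota^*\tilde g$. Put $g_j=(\phi\circ\iota)^{-2}\tilde g_j$. For large $j$, Lemma \ref{triple} applies to $(g_j,\phi\circ\iota)$. It gives stable triples with $h=v_j^*g_j$ and with $\varrho\geq\delta$ on $\mathcal G$. Letting $j\to\infty$ in Proposition \ref{local}(i), we get
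\begin{equation}\label{small}
\area_{v^*g}(\mathcal G\cap D_{2r_1})\leq a.
\end{equation}

We claim that $d(v,x_0)<1$ on $D_{r_1}$. Otherwise the function $f=\min\{d(v,x_0),2\}$ takes both values $0$ and $1$ on $D_{r_1}$. By (\ref{small}), $\int_{D_{2r_1}}|\nabla f|^2\leq a$. So there is $s\in(r_1,2r_1)$ such that the oscillation of $f$ on $\partial D_s$ is at most $(2\pi a/\log2)^{1/2}<\frac14$. One of the numbers $0$ and $1$ then has distance more than $\frac14$ from $f(\partial D_s)$. Hence there is $x\in v(D_s)$ with $d(x,x_0)\leq1$ and $B(x,\frac14)\cap v(\partial D_s)=\emptyset$. This gives $\area_{v^*g}(\mathcal G\cap D_s)\geq c_0>a$, contradicting (\ref{small}). The claim follows.

In particular $D_{r_1}\subset\mathcal G$. Apply Proposition \ref{local}(ii) to $v_j$ and let $j\to\infty$. We obtain $d(v(D_{r_1}),v(\partial D))\leq C_0$, and so $d(x_0,v(\partial D))\leq C_1$. This contradicts the choice of $r$ and completes Step 2.

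\vspace{0.2cm}
Thus $M$ is contractible and simply connected at infinity. By Freedman's theorem \cite{Fr}, such a four-manifold is homeomorphic to $\mathbb{R}^4$. \hfill$\Box$

\vspace{0.2cm}
\noindent{\bf Proof of Corollary \ref{cor}.} A nontrivial finite group cannot act freely on a contractible manifold, so the first sentence follows from Theorem \ref{main}. The fundamental group at infinity of the interior of $X$ is $\pi_1(\partial X)$, which gives the second. \hfill$\Box$

\vspace{0.2cm}
\noindent{\bf Proof of Theorem \ref{radius}.} Parametrize the disk conformally. It suffices to treat each slightly smaller disk. Lemma \ref{triple} with $\phi=1$ then gives a stable triple with $\varrho\geq\sigma/2$. Let $h'$ and $\theta$ be as in Proposition \ref{scalar}.

We argue as in Schoen-Yau \cite{SY83}. Join a given interior point to $\partial D$ by a shortest path for $e^{2\theta}h'$, and parametrize it by $h'$-arc length $s\in[0,L]$. The second variation of length for $e^{2\theta}h'$, with test function $e^{\theta/2}\psi$ and $\psi(0)=\psi(L)=0$, gives
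\[
\int_0^L(K'-\Delta'\theta)\psi^2\,ds\leq\int_0^L\big(\psi_s+\tfrac12\theta_s\psi\big)^2ds\leq\int_0^L\big(2\psi_s^2+\tfrac12\theta_s^2\psi^2\big)ds.
\]
By (\ref{first}), $\frac\sigma8\int\psi^2\leq2\int\psi_s^2$. Taking $\psi=\sin(\pi s/L)$ we get $L\leq4\pi/\sqrt\sigma$. Since $h'\geq4h$, the $h$-length of the path is at most $2\pi/\sqrt\sigma$. \hfill$\Box$

\appendix
\section{Appendix: removing branch points}

A branch point adds a positive atom to $\Delta\lambda$, so (\ref{signs}) fails for branched disks. Here we approximate least area disks by immersed stable ones. Throughout, $(W,\tilde g)$ is a real analytic Riemannian four-manifold, and $u:D\to W$ is a disk as in (E2) which has least area among disks in $W$. The map $u$ is real analytic in the interior, and its interior branch points are isolated.

\begin{lem}\label{inj} (cf. Osserman \cite{O})
The map $u$ is locally injective in the interior of $D$.
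\end{lem}

\noindent{\bf Proof.} Suppose this fails at $z_0$, which must be a branch point. Apply the curve selection lemma to the semianalytic set $\{(z,z'):z\neq z',\ u(z)=u(z')\}$. It gives analytic arcs $c_1,c_2$ issuing from $z_0$ with $u\circ c_1=u\circ c_2$ and $c_1(t)\neq c_2(t)$ for $t>0$. After shortening the arcs, $u\circ c_1$ is injective, so the arcs meet only at $z_0$.

Slit $D$ along $c_1\cup c_2$, and close each of the two banks of the slit on itself by identifying $c_1(t)$ with $c_2(t)$. The result is again a disk. On it, $u$ induces a continuous, piecewise smooth map with the same boundary values and the same area. This map has least area, so it has no crease along the seams.

By unique continuation, the sheets of $u$ through $c_1(t)$ and $c_2(t)$ then coincide for small $t>0$. So $z_0$ is a false branch point. But in any codimension, a least area disk which is injective on the boundary has no false interior branch points \cite{Gu,GOR}. \hfill$\Box$

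\vspace{0.2cm}
We shall use Moore's theorem \cite{Mo}: for a generic metric on a closed manifold of dimension at least four, every branched minimal sphere which is not a nontrivial cover of another minimal surface is immersed.

\begin{prop}\label{approx}
Let $r<1$. There exist a four-manifold $U$, a local diffeomorphism $\iota:U\to W$, metrics $\tilde g_j$ on $U$ converging smoothly to $\iota^*\tilde g$, and conformal immersions $u_j$ of a neighborhood of $D_r$ into $U$, such that each $u_j$ is minimal and stable for $\tilde g_j$, and the $u_j$ converge smoothly to a lift of $u$.
\end{prop}

\noindent{\bf Proof.} Choose $r<a<b<c<1$ such that there are no branch points in $\{a\leq|z|\leq c\}$.

\vspace{0.2cm}
\noindent{\bf Step 1.} \emph{Separating the sheets.} By Lemma \ref{inj} there is $\eta>0$ such that $u(z)\neq u(z')$ for $z,z'\in D_c$ with $0<|z-z'|\leq3\eta$. By compactness there is $\varepsilon>0$ such that $d(u(z),u(z'))\geq2\varepsilon$ if in addition $|z-z'|\geq\eta$. On the set
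\[
\{(z,x)\in D_c\times W:\ d(u(z),x)<\varepsilon\}
\]
declare $(z,x)\sim(z',x)$ if $|z-z'|<\eta$. By the choice of $\varepsilon$ this is an equivalence relation. The quotient $U'$ is a Hausdorff manifold with charts $\{z\}\times B(u(z),\varepsilon)$. The map $\iota[z,x]=x$ is a local diffeomorphism, and $\bar u(z)=[z,u(z)]$ is an injective lift of $u|_{D_c}$.

\vspace{0.2cm}
\noindent{\bf Step 2.} \emph{Closing up the disk.} Let $C=\{|z|\geq b\}$ in the Riemann sphere $\mathbb{S}^2$. Give $C$ a conformal metric which continues $u^*\tilde g$ smoothly across $|z|=b$ and has $\area C>\area u|_{D_b}$. Let $X$ be the space obtained by attaching $C$ to $W$ along $u|_{\partial D_b}$.

Near the embedded annulus $\bar u(\{a\leq|z|\leq b\})$ use normal exponential coordinates $(z,y)$, with $y$ in a small disk $B^2\subset\mathbb{R}^2$. By means of these coordinates, glue $\{|z|>a\}\times B^2\subset\mathbb{S}^2\times B^2$ to a thin neighborhood $U\subset U'$ of $\bar u(D_a)$. This gives a four-manifold $N_0$. The map $\bar u$ extends by $z\mapsto(z,0)$ to an injective map $f_0:\mathbb{S}^2\to N_0$.

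Let $0\leq\chi\leq1$ be a cutoff function of $|z|$ which equals $1$ on the gluing region and $0$ near $C$. Define $\Pi:N_0\to X$ by $\Pi=\iota$ on $U$, and
\[
\Pi(z,y)=\exp_{u(z)}(\chi y)\quad(a<|z|\leq b),\qquad\Pi(z,y)=z\quad(z\in C).
\]
Let $g_0$ be the pullback by $\Pi$ of the metrics on $W$ and $C$, plus $(1-\chi)|dy|^2$. If $B^2$ is small, $g_0$ is a smooth Riemannian metric, and it equals $\iota^*\tilde g$ on $U$. The map $\Pi$ does not increase lengths, and $f_0$ is conformal, with area
\[
A_0=\area u|_{D_b}+\area C<2\area C.
\]

Let $N_1$ be the double of a compact neighborhood of $f_0(\mathbb{S}^2)$ in $N_0$. Choose a smooth map $\kappa:N_1\to N_0$ which is the identity near $f_0(\mathbb{S}^2)$. Choose a metric $g_1\geq\kappa^*g_0$ on $N_1$ which equals $g_0$ near $f_0(\mathbb{S}^2)$. We shrink $U$ so that it lies in this region.

\vspace{0.2cm}
\noindent{\bf Step 3.} \emph{The sphere $f_0$ is minimizing.} For a smooth $f:\mathbb{S}^2\to N_1$ let $\deg f$ be the degree of the composition of $\Pi\circ\kappa\circ f$ with $X\to X/W\cong\mathbb{S}^2$. Then $\deg f_0=1$. The part of $\Pi\circ\kappa\circ f$ lying over $C$ has area at least $|\deg f|\area C$. We claim that
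\begin{equation}\label{minimizing}
\deg f\neq0\quad\Longrightarrow\quad\area_{g_1}f\geq A_0.
\end{equation}
We may assume that $\area_{g_1}f<2\area C$. By the area formula, some regular value $w$ in the interior of $C$ then has exactly one preimage. Remove a small disk around this preimage, and retract $C\setminus\{w\}$ onto $\partial C$. We obtain a disk in $W$ which spans $u|_{\partial D_b}$ and has area at most $\area_{g_1}f-\area C$. Since $u|_{D_b}$ has least area, (\ref{minimizing}) follows.

\vspace{0.2cm}
\noindent{\bf Step 4.} \emph{Perturbing the metric.} Let $\omega\geq0$ be a smooth function on $N_1$ which vanishes exactly on $f_0(\mathbb{S}^2)$. Fix $t>0$, and let $g^{(k)}$ be generic metrics converging smoothly to $g_t':=(1+t\omega)g_1$.

By (E1) there are stable branched $g^{(k)}$-minimal spheres $f_k$ with $\deg f_k\neq0$ and area at most $A_0+o(1)$. As $A_0<2\area C$, we have $\deg f_k=\pm1$ for large $k$. So $f_k$ is not a nontrivial cover, and by Moore's theorem it is immersed.

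A subsequence converges to a bubble tree, with no loss of area or homology \cite{Pa}. Some component $f$ has nonzero degree. By (\ref{minimizing}),
\[
A_0\leq\area_{g_1}f\leq\area_{g_t'}f\leq A_0.
\]
Hence $f$ is the only nonconstant component, and after reparametrization $f_k\to f$ smoothly. Moreover $\omega\circ f=0$. Since $f_0$ is injective and $f$ is conformal of degree $\pm1$, the map $f_0^{-1}\circ f$ is a conformal or anticonformal automorphism of $\mathbb{S}^2$. We may therefore assume that $f=f_0$.

Finally let $t\to0$, take a diagonal sequence, and restrict the metrics to $U$ and the maps to the interior of $D_a$. \hfill$\Box$

\end{document}
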